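# The sharp bounds for the Pólya functional in every dimension and for every norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every bounded convex domain $\Omega\subset\mathbb R^N$, $N\ge2$, satisfies
$$\frac{\pi^2}{2(N+1)(N+2)}<\frac{\lambda(\Omega)T(\Omega)}{|\Omega|}<\frac{\pi^2}{12},$$
where $\lambda$ is the first Dirichlet eigenvalue and $T$ is the torsional rigidity. Both constants are sharp. This proves a conjecture of van den Berg, Buttazzo and Pratelli, previously known only for $N=2$. We also find the sharp constants for every anisotropic $p$-Laplacian, and they do not depend on the norm. The main new tool is a monotonicity formula for an Abel transform of the distribution function of the torsion function. It gives the sharp lower bound for every positive moment of the torsion function in terms of its maximum. Finally, we show that the upper bound $\pi^2/12$ holds for all simply or doubly connected planar domains.

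## 1. Introduction

### Known results

Pólya's inequality states that $F(\Omega)=\lambda(\Omega)T(\Omega)/|\Omega|\le1$. The constant $1$ is optimal among all open sets [4]. For convex sets, van den Berg, Buttazzo and Pratelli [3, Conjecture 4.2] conjectured that
$$\inf F=\frac{\pi^2}{2(N+1)(N+2)},\qquad \sup F=\frac{\pi^2}{12},$$
these values being approached by thin cones and thin slabs. They also left open whether optimal domains exist.

After results for special shapes [1, 5], Deng [11] recently proved the conjecture for $N=2$. For the lower bound he proved the conjecture of Henrot, Lucardesi and Philippin [13] that, on a planar convex domain, the mean of the torsion function is at least one third of its maximum. That proof uses an Airy stress potential and planar mixed areas.

To our knowledge, the best results beyond the planar convex case are the following.

* For convex sets with $N\ge3$, one has $F\ge\pi^2/(4N(N+2))$, for instance by the inradius estimates of Buttazzo, Guarino Lo Bianco and Marini [7]. Also $\sup F<1$ [4].
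* The mean-to-max ratio of the torsion function of a convex set is at least $2/(N(N+2))$ [10].
* For the $p$-Laplacian, Briani, Buttazzo and Prinari [6] gave non-sharp bounds on convex sets, and found the optimal constants for the limit problem of infinitely thin domains.
* For simply connected planar domains, $\sup F<1$ [2].

### New results

Let $N\ge2$, $1<p<\infty$ and $q=p/(p-1)$. Let $K\subset\mathbb R^N$ be an origin-symmetric convex body, $H$ its support function, and $\|\cdot\|$ the norm with unit ball $K$. Thus $x\cdot\xi\le\|x\|H(\xi)$. Put
$$\lambda(\Omega)=\inf_{0\ne v\in W^{1,p}_0(\Omega)}\frac{\int_\Omega H(\nabla v)^p}{\int_\Omega|v|^p},\qquad J(v)=\int_\Omega\Big(v-\frac1pH(\nabla v)^p\Big).$$
The *torsion function* $u$ is the maximizer of $J$ on $W_0^{1,p}(\Omega)$. We write
$$T(\Omega)=\int_\Omega u=q\max J,\qquad M=\sup u,\qquad F(\Omega)=\lambda(\Omega)\Big(\frac{T(\Omega)}{|\Omega|}\Big)^{p-1}.$$
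Let $R$ and $D$ be the inradius and diameter of $\Omega$ in the norm $\|\cdot\|$, and let $\varepsilon(\Omega)=R/D$. The first eigenvalue of the $p$-Laplacian on $(-1,1)$ is
$$\Lambda=(p-1)\Big(\frac{\pi}{p\sin(\pi/p)}\Big)^p.$$
For real $\alpha>0$ we write $\binom{N+\alpha}{N}=\prod_{j=1}^N(1+\alpha/j)$.

**Theorem 1.** There is $c=c(N,p)>0$ such that, for every norm and every bounded convex domain $\Omega\subset\mathbb R^N$,
$$\Lambda\binom{N+q}{N}^{1-p}\big(1+c\,\varepsilon(\Omega)^{2p}\big)\ \le\ F(\Omega)\ \le\ \Lambda\,(q+1)^{1-p}\big(1-c\,\varepsilon(\Omega)\big).$$
For every norm, $\Lambda\binom{N+q}{N}^{1-p}$ and $\Lambda(q+1)^{1-p}$ are the infimum and supremum of $F$ over bounded convex domains. Neither is attained, and $\varepsilon\to0$ along every extremizing sequence.

For $p=2$ and the Euclidean norm, this is the conjecture of [3]. The lower bound comes from the next theorem, which is the heart of the paper.

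**Theorem 2.** Let $\Omega$ be a bounded convex domain and let the norm be arbitrary. Put $z=(qu)^{1/q}$ and $r=\max z$, and define
$$V(s)=\gamma\int_0^1\frac{|\{z>s/\tau\}|}{(1-\tau^q)^{1/q}}\,d\tau,\qquad \gamma=\frac{q\sin(\pi/q)}{\pi},$$
so that $V(0)=|\Omega|$. Then
$$s\longmapsto \frac{V(s)}{(r-s)^N}\quad\text{is nondecreasing on }[0,r).$$
Moreover, for every $m>0$ there is $c=c(N,p,m)>0$ such that
$$\frac1{|\Omega|}\int_\Omega\Big(\frac uM\Big)^m\ \ge\ \frac{\Gamma(1/q)\,\Gamma(m+1)}{\Gamma(m+1/q)}\binom{N+qm}{N}^{-1}\big(1+c\,\varepsilon(\Omega)^{2p}\big).\tag{1}$$
The leading constant in (1) is sharp for every norm.

For $p=2$ and $m=1$ we get the sharp $N$-dimensional form of the Henrot–Lucardesi–Philippin inequality:
$$T(\Omega)>\frac{4}{(N+1)(N+2)}\,M\,|\Omega|.\tag{2}$$

In the classical planar setting, the upper bound does not require convexity.

**Theorem 3.** Let $p=N=2$ and let the norm be Euclidean. Every simply or doubly connected domain of finite area satisfies $\lambda(\Omega)T(\Omega)\le\frac{\pi^2}{12}|\Omega|$. The constant is sharp.

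For convex domains, Theorems 1 and 2 and Lemmas 4 and 5 below give the chain
$$\bigg[(q+1)\binom{N+q}{N}^{-1}\bigg]^{1/q}r\ \le\ \Big(\frac{(q+1)T}{|\Omega|}\Big)^{1/q}\ \le\ \Big(\frac\Lambda\lambda\Big)^{1/p}\ \le\ r\ \le\ R.$$
It contains both the anisotropic Makai inequality and the anisotropic Hersch–Protter inequality of [7].

### Method

The lower bound starts from the fact that the hypograph of $z$ is convex and contains a half-ball of radius $r$ for a suitable norm on $\mathbb R^{N+1}$. We combine this with a new divergence identity whose remainder is a positive multiple of the mean curvature of the level sets.

The upper bound applies Pólya's torsion–perimeter inequality to all superlevel sets. These sets are then parametrized by their torsional rigidity, in the spirit of Kohler-Jobin [15]. For planar convex domains and $p=2$, this mechanism and the resulting test function are due to Deng [11]. We give a shorter version that works for all $N$, $p$ and $H$, has a remainder of optimal order, and also yields Theorem 3.

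## 2. Preliminaries

Throughout, $c$ denotes positive constants depending only on $N$ and $p$, and also on $m$ in the proof of (1). In Sections 2 and 3, $\Omega$ is bounded and convex.

Until Section 5 we assume that $H$ is *smooth*, meaning that $H\in C^\infty(\mathbb R^N\setminus\{0\})$ and $D^2(H^2)>0$ there. Then $u$ is the weak solution of
$$-\operatorname{div}\big(H(\nabla u)^{p-1}\nabla H(\nabla u)\big)=1.$$
We use the comparison principle and standard regularity theory [22]: $u$ is positive in $\Omega$, belongs to $C^1(\Omega)\cap C(\overline\Omega)$, vanishes on $\partial\Omega$, and is $C^\infty$ where $\nabla u\ne0$. We also use the following theorem.

**Power concavity.** *If $\Omega$ is bounded and convex, then $u^{1/q}$ is concave.*

This is due to Makar-Limanov and Kennington [14] for the Laplacian, to Sakaguchi [19] for the $p$-Laplacian, and to Mosconi, Riey and Squassina [16] in the anisotropic case.

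The anisotropic perimeter is $P(E)=\int_{\partial E}H(\nu)\,d\mathcal H^{N-1}$. On convex sets it is a multiple of a mixed volume, so it is monotone under inclusion [20]. If $E,E'$ are bounded convex domains and $E$ has diameter at most $D$, then
$$E+\delta K\subset E'\quad\Longrightarrow\quad P(E')\ge(1+\delta/D)\,P(E).\tag{3}$$
Indeed, we may assume $0\in E$. Then $E\subset DK$, so $(1+\delta/D)E\subset E'$.

Place the origin at a maximum point of $u$. The set $\{z=r\}$ is convex and, by the equation, has empty interior. Hence it is a null set. By concavity, $\nabla u\neq0$ on $\Omega'=\{0<z<r\}$. On $\Omega'$ define
$$g=H(\nabla u)^{p-1},\qquad n=\nabla H(\nabla u),\qquad X=gn,\qquad \kappa=-\operatorname{div}n,$$
$$h=(z^q+g^q)^{1/q},\qquad \rho=(r^q-z^q)^{1/q}.$$
The last formula defines $\rho$ on all of $\overline\Omega$. We have
$$\|n\|=1,\qquad n\cdot\nabla u=H(\nabla u)=g^{q-1},\qquad \nabla z=z^{1-q}\nabla u.$$
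Since $n=\nabla H(\nabla z)$, the convexity of $H$ and the concavity of $z$ give
$$\kappa=-\operatorname{tr}\big(D^2H(\nabla z)D^2z\big)\ge0.$$
From $\operatorname{div}X=-1$ and $z^q=qu$ we obtain
$$n\cdot\nabla g=g\kappa-1,\qquad n\cdot\nabla (z^q)=qg^{q-1},\qquad n\cdot\nabla (h^q)=qg^q\kappa\ge0.\tag{4}$$

For $0<s<r$, the set $E_s=\{z>s\}$ is smooth and convex. Its outer normal satisfies $-n\cdot\nu=H(\nu)$, and the equation gives
$$|E_s|=\int_{\partial E_s}gH(\nu)\,d\mathcal H^{N-1}.\tag{5}$$

**Lemma 4.**

1. $h\le r$ on $\Omega'$. Equivalently, $g\le\rho$.
2. The function $\rho$ is $1$-Lipschitz for $\|\cdot\|$. Also $rK\subset\overline\Omega$ and $N^{-1/p}R\le r\le R$.
3. On $\Omega'$,
$$z-x\cdot\nabla z\ \ge\ r\,(h/z)^{q-1}.\tag{6}$$

Part 1 is the known $P$-function bound; see [9, 10].

*Proof.* 1. Follow the integral curve of $n$ from a point $x\in\Omega'$. On each compact set $\{u(x)\le u\le M-\delta\}$, the function $u$ increases along the curve at a rate bounded away from zero. Hence $u\to M$ along the curve. By continuity of $\nabla u$, it follows that $g\to0$, so $h\to r$. By (4), $h$ is nondecreasing along the curve.

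2. On $\Omega'$ we have $H(\nabla\rho)=(g/\rho)^{q-1}\le1$. Since $\rho$ is continuous and vanishes on $\Omega\setminus\Omega'$, it is $1$-Lipschitz. In particular $\rho(x)\le\|x\|$. As $\rho=r$ on $\partial\Omega$, we get $rK\subset\overline\Omega$ and $r\le R$. An inscribed ball $x_1+RK$ has torsion function $N^{1-q}(R^q-\|x-x_1\|^q)/q$. Comparison gives $r\ge N^{-1/p}R$.

3. Fix $x\in\Omega'$ and evaluate $z,g,h,n$ at $x$. The point $y=-(rg/h)\,n$ lies in $rK$. By part 2,
$$z(y)\ge(r^q-\|y\|^q)^{1/q}=rz/h.$$
Concavity of $z$ now gives
$$z-x\cdot\nabla z\ \ge\ z(y)-y\cdot\nabla z(x)\ \ge\ \frac rh\big(z+z^{1-q}g^q\big)=r\,(h/z)^{q-1}.\qquad\square$$

Let $\phi$ be the first eigenfunction of the $p$-Laplacian on $(-1,1)$, normalized by $\phi(0)=1$. It is even and decreases on $[0,1]$ to $\phi(1)=0$. For $0\le y\le 1$ it satisfies
$$|\phi'(y)|^{p-1}=\Lambda\int_0^y\phi^{p-1},\qquad \int_0^1|\phi'|^p=\Lambda\int_0^1\phi^p.\tag{7}$$

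The next inequality is due to Payne [17], and to [9] in the anisotropic case. We include a proof.

**Lemma 5.** $\lambda(\Omega)\ge\Lambda r^{-p}$.

*Proof.* Scale so that $r=1$. The function $w=(|\phi'|/\phi)^{p-1}$ satisfies $w(0)=0$ and $w'=\Lambda+(p-1)w^q$ on $[0,1)$. In particular $w(y)\ge\Lambda y$.

Put $Y=\rho^{-1}w(\rho)X$ and $\sigma=(g/\rho)^q\le1$. Since $X\cdot\nabla\rho=-\rho\sigma$, on $\Omega'$ we have
$$-\operatorname{div}Y=(1-\sigma)\frac{w(\rho)}\rho+\sigma w'(\rho)\ge\Lambda+(p-1)\|Y\|^q.$$
Multiply by $|v|^p$ with $v\in C_c^\infty(\Omega)$, integrate over $\Omega\setminus E_s$, and let $s\uparrow1$. The boundary term tends to zero, because $\|Y\|\le w(\rho)$ and $P(E_s)\le P(\Omega)$. By Young's inequality,
$$\int\big(\Lambda+(p-1)\|Y\|^q\big)|v|^p\le p\int|v|^{p-1}\|Y\|H(\nabla v)\le\int H(\nabla v)^p+(p-1)\int\|Y\|^q|v|^p.$$
Cancelling the last term proves the lemma. $\square$

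## 3. The monotonicity formula and the lower bounds

### A divergence identity

**Lemma 6.** Fix $0<s<r$. On $E_s\cap\Omega'$ put
$$\zeta=(z^q-s^q)^{1/q},\qquad t_0=\frac sh,\qquad \omega=\zeta^{q-1}\int_{t_0}^1\frac{t^{q-1}(t-t_0)}{(\zeta^q+t^qg^q)^2}\,dt>0.$$
Then
$$\int_{E_s}\frac1\zeta\Big(\frac{s\,h^{q-1}}{z^q}-1\Big)dx=Q(s),\qquad\text{where}\quad Q(s):=q\int_{E_s}g^{q+1}\kappa\,\omega\,dx\ge0.\tag{8}$$

*Proof.* Let $W$ be a smooth function of the two variables $a=z^q$ and $b=g^q$. By (4),
$$\operatorname{div}(WX)=-\big[W+qb(W_b-W_a)\big]+qg^{q+1}\kappa W_b.\tag{9}$$
The bracket equals the derivative of $gW$ with respect to $g$ when $h^q=a+b$ is held fixed. We choose
$$W=\int_{t_0}^1\frac{\zeta^{q-1}}{\zeta^q+t^qg^q}\,dt.$$
We will use the identities
$$\zeta^q+g^q=(1-t_0^q)h^q,\qquad \zeta^q+t_0^qg^q=(1-t_0^q)z^q.\tag{10}$$

*The bracket in (9).* With $\Theta(y)=\int_0^y(1+t^q)^{-1}dt$, we have
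$$gW=\Theta(g/\zeta)-\Theta(t_0g/\zeta).$$
When $h$ is fixed, so are $t_0$ and $\zeta^q+g^q$. Then $\partial_g(g/\zeta)=(\zeta^q+g^q)/\zeta^{q+1}$, and for constant $t$,
$$\partial_g\,\Theta(tg/\zeta)=\frac{t\,(\zeta^q+g^q)}{\zeta\,(\zeta^q+t^qg^q)}.$$
Taking $t=1$ and $t=t_0$ and using (10), we find that the bracket equals $\zeta^{-1}(1-sh^{q-1}/z^q)$.

*The derivative $W_b$.* When $a$ is fixed, so is $\zeta$, and $\partial_bt_0=-t_0/(qh^q)$. Therefore
$$W_b=\zeta^{q-1}\bigg[\frac{t_0}{qh^q(\zeta^q+t_0^qb)}-\int_{t_0}^1\frac{t^q\,dt}{(\zeta^q+t^qb)^2}\bigg].$$
By (10),
$$\int_{t_0}^1\frac{t^{q-1}\,dt}{(\zeta^q+t^qb)^2}=\frac{1-t_0^q}{q(\zeta^q+t_0^qb)(\zeta^q+b)}=\frac1{qh^q(\zeta^q+t_0^qb)}.$$
Hence $W_b=-\omega$, and (9) becomes
$$\operatorname{div}(WX)=\frac1\zeta\Big(\frac{s\,h^{q-1}}{z^q}-1\Big)-qg^{q+1}\kappa\,\omega.\tag{11}$$

*Integration.* Integrate (11) over $\{s+\delta<z<r-\delta\}$ and let $\delta\downarrow0$. Both boundary surfaces have anisotropic area at most $P(\Omega)$, and $\|WX\|=gW$ tends to zero uniformly on each:

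* As $z\downarrow s$, the function $g$ stays between two positive constants, and $W\le\zeta^{q-1}(sg/r)^{-q}\to0$.
* As $z\uparrow r$, we have $gW\le g/\zeta\to0$.

The function $1/\zeta$ is integrable on $E_s$, because $q>1$ and $\nabla z\ne0$ on $\partial E_s$. Dominated convergence for the first term on the right of (11), and monotone convergence for the second, give (8). $\square$

### Proof of the monotonicity formula

Set $\Psi_s(z)=0$ for $z\le s$. For $z>s$ set
$$\Psi_s(z)=\gamma\int_{s/z}^1\frac{d\tau}{(1-\tau^q)^{1/q}}=\gamma\int_s^z\frac{d\sigma}{(z^q-\sigma^q)^{1/q}}.$$
Then $V(s)=\int_\Omega\Psi_s(z)\,dx$. By the second expression and Tonelli's theorem, $V$ is absolutely continuous on $[0,r]$, with
$$-V'(s)=\gamma\int_{E_s}\frac{dx}\zeta\qquad\text{for a.e. }s.$$
By the first expression, $\Psi_s'(z)=\gamma s/(z\zeta)$ for $z>s$. Thus, for $0<s<r$, the function $\Psi_s(z)$ belongs to $W^{1,1}(\Omega)$ and has compact support. Integrating by parts and applying (6) and then (8), we get
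$$\begin{aligned}N\,V(s)&=-\int_{E_s}\Psi_s'(z)\,x\cdot\nabla z\,dx\\&\ge\gamma\int_{E_s}\frac1\zeta\Big(r\,\frac{s\,h^{q-1}}{z^q}-s\Big)dx\\&=-(r-s)V'(s)+\gamma r\,Q(s).\end{aligned}$$
That is, for a.e. $s\in(0,r)$,
$$\frac{d}{ds}\,\frac{V(s)}{(r-s)^N}\ \ge\ \frac{\gamma r\,Q(s)}{(r-s)^{N+1}}\ \ge\ 0.\tag{12}$$

### Proof of (1)

Scale so that $r=1$. We claim that
$$Q(s)\ge c\,\varepsilon(\Omega)^{2p}|\Omega|\qquad\text{for }0<s\le\tfrac14.\tag{13}$$
We restrict the integral defining $Q(s)$ to the shell $S=\{1/2<z<3/4\}$ and estimate its three factors.

First, on $S$ we have $\zeta\ge z-s\ge1/4$ and $t_0\le1/2$. Also $\zeta^q+t^qg^q\le h^q\le1$ for $t\le1$. Hence $\omega\ge c$.

Second, concavity gives
$$1=z(0)\le z-x\cdot\nabla z\le\tfrac34+D\,(g/z)^{q-1}\qquad\text{on }S.$$
Hence $g\ge\frac12(4D)^{1-p}$, and so $g^{q+1}\ge cD^{1-2p}$.

Third, since $\rho$ is $1$-Lipschitz, we have $E_{3/4}+\delta K\subset E_{1/2}$ with
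$$\delta=(1-2^{-q})^{1/q}-(1-(3/4)^q)^{1/q}>0.$$
Concavity also gives $\frac14\Omega\subset E_{3/4}$. By the divergence theorem, (3), and (5) with $g\le 1$,
$$\int_S\kappa=P(E_{1/2})-P(E_{3/4})\ge\frac\delta DP(E_{3/4})\ge\frac\delta D|E_{3/4}|\ge\frac{c}{D}|\Omega|.$$

Together these estimates give $Q(s)\ge cD^{-2p}|\Omega|$. Since $R\le N^{1/p}$ by Lemma 4, the claim (13) follows.

Integrating (12), we obtain
$$V(s)\ge|\Omega|(1-s)^N\big(1+c\,\varepsilon(\Omega)^{2p}\min\{s,\tfrac14\}\big).\tag{14}$$
Let $\alpha=qm$, so that $z^\alpha=(u/M)^m$. The layer-cake formula and the beta integral give
$$\int_0^1\alpha s^{\alpha-1}V(s)\,ds=\gamma\int_0^1\frac{\tau^\alpha\,d\tau}{(1-\tau^q)^{1/q}}\int_\Omega z^\alpha=\frac{\Gamma(m+1/q)}{\Gamma(1/q)\Gamma(m+1)}\int_\Omega\Big(\frac uM\Big)^m.$$
Since $\int_0^1\alpha s^{\alpha-1}(1-s)^Nds=\binom{N+\alpha}{N}^{-1}$, inequality (1) follows from (14). $\square$

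### Proof of the lower bound in Theorem 1

Since $qM=r^q$, inequality (1) with $m=1$ reads
$$\frac{T}{|\Omega|}\ge r^q\binom{N+q}{N}^{-1}\big(1+c\,\varepsilon(\Omega)^{2p}\big).$$
Raise this to the power $p-1$, note that $q(p-1)=p$, and apply Lemma 5. $\square$

**Remark.** For the Laplacian on a smooth convex domain, there is a second proof of the non-strict form of (2). Consider the smooth convex body
$$C=\{(x,w)\in\overline\Omega\times\mathbb R^2:\ |w|^2\le2u(x)\}\subset\mathbb R^{N+2}.$$
It has volume $2\pi T$. By Lemma 4, it contains a Euclidean ball of radius $r=\sqrt{2M}$. After integration over the circles $|w|=z(x)$, its surface element is $2\pi h\,dx$. By (4), the sum of its principal curvatures is $(2+g^3\kappa/h^2)/h\ge2/h$. Its quermassintegral $W_2(C)$ therefore satisfies $(N+1)(N+2)W_2(C)\ge4\pi|\Omega|$. Monotonicity of mixed volumes gives $|C|\ge r^2W_2(C)$, which yields the inequality.

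## 4. The upper bounds

We treat two cases together.

* **(A)** $\Omega$ is bounded and convex, and $H$ is smooth.
* **(B)** $p=N=2$, $H$ is Euclidean, and $\Omega$ is a smooth bounded domain with at most two boundary curves.

In case (A), every $t\in(0,M)$ is a regular value of $u$. In case (B), almost every $t$ is, by Sard's theorem.

In case (B) we use the theorem of Sz.-Nagy [21] and Hartman [12]. For a smooth bounded planar domain $E$ with $j$ boundary curves, it states that the area $A(s)$ of $\{x\in E:\operatorname{dist}(x,\partial E)>s\}$ satisfies
$$-A'(s)\le P(E)+2\pi(j-2)s$$
for almost every $s$ smaller than the inradius.

The next lemma is Pólya's torsion–perimeter inequality [18], with a remainder. The anisotropic inequality without remainder is in [8].

**Lemma 7.** Let $t\in(0,M)$ be a regular value of $u$, and let $E=\{u>t\}$. Then
$$(q+1)\,T(E)\,P(E)^q\ge\big(1+\eta\,\mathbf 1_{\{t<M/2\}}\big)|E|^{q+1},\tag{15}$$
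where $\eta=c\,\varepsilon(\Omega)\le 1$ in case (A) and $\eta=0$ in case (B).

*Proof.* Let $d_E$ be the $\|\cdot\|$-distance to $\partial E$, and let $A(s)=|\{x\in E:d_E(x)>s\}|$. Since $H(\nabla d_E)=1$ a.e., the coarea formula shows that $A$ is absolutely continuous. We claim that
$$-A'(s)\le \frac{P(E)}{1+\beta s}\quad\text{for a.e. }s>0,\tag{16}$$
with $\beta=1/D$ in case (A) and $\beta=0$ in case (B).

In case (A), the coarea formula gives $-A'(s)=P(\{x\in E:d_E(x)>s\})$, and (16) follows from (3).

In case (B), let $U$ be the region enclosed by an inner boundary curve of a component of $E$. If $U\subset\Omega$, then $u>t$ in $U$ by the minimum principle. Then $u>t$ on both sides of the curve, which is impossible at a regular value. So $U$ contains a hole of $\Omega$. Distinct inner curves of one component enclose disjoint regions. Hence each component of $E$ has at most two boundary curves. Summing the Sz.-Nagy–Hartman inequality over the components gives (16).

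Now take $v=\psi(d_E)$, where $\psi(0)=0$ and $\psi'=(A/P(E))^{q-1}$. Then
$$\int_Ev=P(E)^{1-q}\int_0^\infty A^q,\qquad \int_EH(\nabla v)^p=P(E)^{-q}\int_0^\infty A^q(-A')\le\int_Ev.$$
Thus $T(E)\ge qJ(v)\ge\int_Ev$. By (16) and an integration by parts,
$$(q+1)T(E)P(E)^q\ge(q+1)\int_0^\infty A^q(-A')(1+\beta s)\,ds=|E|^{q+1}+\beta\int_0^\infty A^{q+1}.$$

It remains to bound the last term in case (A) when $t<M/2$. Concavity of $z$ gives $E\supset(1-2^{-1/q})\Omega$, so the inradius $R_E$ of $E$ is at least $cR$. By convexity, $A(s)\ge(1-s/R_E)^N|E|$ for $s<R_E$. Hence the last term is at least $c\,(R/D)|E|^{q+1}$. $\square$

**Proposition 8.** In both cases, $F(\Omega)\le\Lambda(q+1)^{1-p}/(1+c\eta)$.

*Proof.* Scale so that $T=|\Omega|/(q+1)$. We must show that $\lambda\le\Lambda/(1+c\eta)$.

*Step 1: a differential inequality.* Let $\mu(t)=|\{u>t\}|$ and $I(t)=\int_t^M\mu$. The torsion function of $\{u>t\}$ is $u-t$, so $I(t)=T(\{u>t\})$. At a regular value,
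$$\mu(t)=\int_{\{u=t\}}gH(\nu),\qquad-\mu'(t)=\int_{\{u=t\}}\frac1{|\nabla u|}=\int_{\{u=t\}}g^{1-q}H(\nu).$$
Hölder's inequality gives $P(\{u>t\})^q\le\mu^{q-1}(-\mu')$. Combining this with (15), we get
$$-\frac{\mu'}\mu\ge\big(1+\eta\,\mathbf 1_{\{t<M/2\}}\big)\frac{\mu}{(q+1)I}\qquad\text{for a.e. }t.\tag{17}$$

*Step 2: a new coordinate.* Put $y(t)=(I(t)/T)^{1/(q+1)}$. This function is locally Lipschitz on $[0,M)$ and decreases strictly from $1$ to $0$. Almost everywhere,
$$\mu=-|\Omega|\,y^qy',\qquad -\frac{y'}y=\frac\mu{(q+1)I}.\tag{18}$$
Since $I$ is convex and $I(M)=0$, we have $y(M/2)\le y_0:=2^{-1/(q+1)}$.

As $\log\mu$ is nonincreasing, $\log(\mu(t)/|\Omega|)\le\int_0^t\mu'/\mu$. So (17) gives $\mu\le|\Omega|\,y\max\{y,y_0\}^\eta$. By (18), this means
$$-y^{q-1}y'\le\max\{y,y_0\}^\eta.\tag{19}$$

*Step 3: the test function.* Define $f$ by
$$f(0)=0,\qquad f'(t)=|\phi'(y(t))|\,y(t)^{1-q}.$$
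By (7), $|\phi'(y)|\le(\Lambda y)^{q-1}$. Hence $f$ is Lipschitz and $f(u)\in W_0^{1,p}(\Omega)$. By (19),
$$f(t)\ge\int_{y(t)}^1|\phi'(\sigma)|\max\{\sigma,y_0\}^{-\eta}\,d\sigma\ge\phi(y(t))\big(1+c\eta\,\mathbf 1_{\{y(t)\le y_0\}}\big).\tag{20}$$
The last step uses $\sigma^{-\eta}\ge1+\eta\log(1/\sigma)$ on $[y_0,1]$, and $\phi\le1$.

Test the torsion equation with $\int_0^uf'(t)^p\,dt$. Using (18) and $p(q-1)=q$, we get
$$\int_\Omega H(\nabla f(u))^p=\int_0^Mf'(t)^p\mu(t)\,dt=|\Omega|\int_0^1|\phi'|^p.$$
On the other hand, (18) and (20) give
$$\int_\Omega f(u)^p=\int_0^Mpf^{p-1}f'\mu\,dt\ge(1+c\eta)|\Omega|\int_0^1p\,\phi^{p-1}|\phi'|\,y\,dy=(1+c\eta)|\Omega|\int_0^1\phi^p.$$
Dividing and using (7) gives $\lambda\le\Lambda/(1+c\eta)$. $\square$

Case (A) is the upper bound of Theorem 1 for smooth norms.

**Proof of Theorem 3.** The domain is conformally equivalent to a disc or to a possibly degenerate annulus. It is therefore the increasing union of smooth bounded domains $\Omega_j$ with at most two boundary curves. By case (B), $F(\Omega_j)\le\pi^2/12$.

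We have $|\Omega_j|\to|\Omega|$. Since $C_c^\infty(\Omega)$ is dense in $W_0^{1,2}(\Omega)$, the variational definitions give $\lambda(\Omega_j)\to\lambda(\Omega)$ and $T(\Omega_j)\to T(\Omega)$. The inequality follows. Sharpness follows from the slabs of Section 6. $\square$

## 5. Arbitrary norms

Let $H$ be any norm. Maximizers of $J$ exist and are nonnegative. They are also unique, by the usual hidden convexity argument. Indeed, if $u_1\ne u_2$ were maximizers, then $v=((u_1^p+u_2^p)/2)^{1/p}$ would satisfy
$$H(\nabla v)^p\le\tfrac12\big(H(\nabla u_1)^p+H(\nabla u_2)^p\big),\qquad\int v>\tfrac12\int(u_1+u_2).$$
The first inequality follows from the triangle and Hölder inequalities. Together they give $J(v)>\max J$, a contradiction.

Choose smooth norms $H_j$ with $H\le H_j\le(1+1/j)H$; see [20]. The corresponding values of $\lambda$, $T$, $R$ and $D$ converge to those for $H$.

The torsion functions $u_j$ form a maximizing sequence for $J$. By Lemma 4 they satisfy $H_j(\nabla u_j)\le R_j^{q-1}$, so they are uniformly Lipschitz. By weak upper semicontinuity of $J$ and uniqueness, $u_j\to u$ uniformly. Hence $M_j\to M$. Since $\Psi_s$ is continuous, we also have $V_j(s)\to V(s)$.

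No constant in Sections 3 and 4 depends on the norm. The monotonicity formula, inequality (1), both bounds of Theorem 1, Lemma 5 and the bound $r\le R$ therefore pass to the limit.

## 6. Sharpness

For the Euclidean norm, the asymptotics of $\lambda$ and $T$ on thin domains are known [3, 6]. We give an argument that covers every norm and every moment.

Applying one invertible linear map to both $K$ and $\Omega$ changes neither $F$ nor the left side of (1). So we may use coordinates $(x',y)\in\mathbb R^{N-1}\times\mathbb R$ in which $(0,1)\in K\subset\{|y|\le1\}$. Then
$$H(\xi',\xi_N)\ge|\xi_N|=H(0,\xi_N).$$
On the Euclidean unit ball $B$ of $\mathbb R^{N-1}$, take either $k\equiv1$ (slab) or $k(x')=1-|x'|$ (double cone). Set
$$\Omega_L=\{(x',y):|x'|<L,\ |y|<k(x'/L)\}.$$
After rescaling $x'$, we work on the fixed domain $G=\Omega_1$ with the norms $H_L(\xi)=H(\xi'/L,\xi_N)$. These satisfy
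$$|\xi_N|\le H_L(\xi)\le|\xi_N|+C|\xi'|/L.$$

*The eigenvalue.* The one-dimensional inequality on vertical segments gives $\lambda(\Omega_L)\ge\Lambda$. For $0<b<1$, test with $\chi(x')\phi(y/b)\mathbf 1_{\{|y|<b\}}$, where $\chi$ is smooth and compactly supported in $\{k>b\}$. This gives $\limsup_{L\to\infty}\lambda(\Omega_L)\le\Lambda b^{-p}$. Hence $\lambda(\Omega_L)\to\Lambda$.

*The torsion function.* Let $J_L$ and $u_L$ be the functional and torsion function on $G$ for $H_L$. Put $u_\infty=(k^q-|y|^q)/q$. For $v\in W_0^{1,p}(G)$ we have $\int_G v=-\int_G y\,\partial_yv$, and so
$$J_L(v)\le\int_G\frac{|y|^q}q-\int_G\Big(\frac{|\partial_yv|^p}p+y\,\partial_yv+\frac{|y|^q}q\Big).\tag{21}$$
The last integrand is nonnegative and strictly convex in $\partial_yv$. It vanishes exactly when $\partial_yv=\partial_yu_\infty$. For each $\delta>0$, it is therefore at least $c_\delta|\partial_yv-\partial_yu_\infty|$ wherever $|\partial_yv-\partial_yu_\infty|\ge\delta$, with $c_\delta>0$ uniform for $|y|\le1$.

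Testing with $\chi(x')u_\infty$ for cutoffs $\chi\uparrow1$ gives $\liminf J_L(u_L)\ge\int_G|y|^q/q$. So the last integral in (21) tends to zero for $v=u_L$. It follows that $\partial_yu_L\to\partial_yu_\infty$ in $L^1(G)$, and hence $u_L\to u_\infty$ in $L^1(G)$.

Since $r\le R\le1$, we have $0\le u_L\le1/q$. Consequently $\max u_L\to1/q$, and all positive moments of $u_L$ converge to those of $u_\infty$.

*Slabs.* Here $T/|\Omega_L|\to1/(q+1)$, so $F(\Omega_L)\to\Lambda(q+1)^{1-p}$.

*Cones.* Here the left side of (1) tends to
$$\int_0^1(1-y^q)^m\,dy\cdot\frac{\int_Bk^{qm+1}}{\int_Bk}=\frac{\Gamma(1+1/q)\Gamma(m+1)}{\Gamma(m+1+1/q)}\,(qm+1)\binom{N+qm}{N}^{-1}.$$
This equals the leading constant in (1). Taking $m=1$ gives $F(\Omega_L)\to\Lambda\binom{N+q}{N}^{1-p}$.

This completes the proofs of Theorems 1, 2 and 3. $\square$

**Remark.** The exponent $1$ of $\varepsilon$ in the upper bound of Theorem 1 is optimal. On the slab $\Omega_L$, cutting off $(1-|y|^q)/q$ in a lateral layer of width one gives $T/|\Omega_L|\ge1/(q+1)-C/L$. Meanwhile $\lambda\ge\Lambda$, and $\varepsilon(\Omega_L)$ is comparable to $1/L$. We do not claim that the exponent $2p$ in the lower bound is optimal.
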